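# Finite sample Bernstein–von Mises theorems for principal components in proportional dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bernstein–von Mises theorems for the leading eigenvalues and spectral projectors of a Gaussian covariance matrix when the dimension $p$ is proportional to the sample size $n$. Earlier theorems for these objects need $p^2\ll n$ at best. The prior has uniformly distributed eigenvectors and draws the eigenvalues from a Dirichlet process. Above the Baik–Ben Arous–Péché threshold, and for an arbitrary unknown bulk spectrum, its uncorrected credible sets have asymptotically exact coverage. The intervals for eigenvalues have optimal length. The error bounds are finite sample, and $p$ may be much larger than $n$ if the effective rank is $O(n)$.

## 1 Introduction

A Bernstein–von Mises (BvM) theorem says that a posterior is close to a Gaussian law, centred at a good estimator and with the sampling variance of that estimator. Credible sets are then confidence sets, and no bias or variance has to be estimated. We refer to [6, 9] for the general theory.

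Let $X_1,\dots,X_n$ be independent $\mathcal N(0,\Sigma^*)$ vectors in $\mathbb R^p$. Principal component analysis (PCA) asks for the leading eigenvalues of $\Sigma^*$ and the corresponding spectral projectors. Gao and Zhou [8] proved BvM theorems for functionals of $\Sigma^*$, including eigenvalues. Silin and Spokoiny [21] justified inverse Wishart credible balls for projectors. Silin [20] gave finite sample bounds for both problems and extended them to general priors.

For eigenvalues and projectors these results require $p^2\ll n$ or a stronger condition. PCA, however, is routinely used with $p$ comparable to $n$. There the sample eigenvalues have a bias of order one and the sample eigenvectors are inconsistent. Both effects depend on the whole unknown spectrum.

Later Bayesian work has addressed the bias. Berger, Sun and Song [5] introduced the shrinkage inverse Wishart prior. Bias corrections and convergence rates for diverging spikes were obtained in [11, 14]. Hierarchical priors for covariance estimation are studied in [23], where Haar credible regions for the leading eigenvector are shown to be exact when the eigenvalues are known. We know of no BvM or coverage theorem for $p\asymp n$ with unknown spectrum.

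We show that such a theorem holds for a prior that learns the spectral distribution. The centres of the limiting Gaussian laws are estimators of the type introduced by Mestre [17] and Bai and Ding [1]. Sampling limit theorems for spiked eigenvalues and eigenvectors are known in many forms [2, 4, 12, 18, 24]. What is new here is the behaviour of the posterior.

Our contributions are the following.

- We prove finite sample BvM theorems for eigenvalues and for the Frobenius error of spectral projectors, for effective rank $O(n)$ and at any fixed distance above the phase transition of [3].
- One prior, which does not use the number of spikes, gives asymptotically exact coverage in both problems. Its intervals for eigenvalues could not be shortened even if the bulk eigenvalues were known.
- The same theorem validates the shrinkage inverse Wishart prior up to $p=o(n/\log n)$.

The proof has two parts. First, after averaging over eigenvectors, the law of the data is within Rényi divergence $\sqrt n$, up to logarithms, of the prior predictive law. Exponential sampling bounds therefore carry over to the posterior. This change of measure is in the spirit of the prior mass arguments in [9]. Second, we integrate by parts on the orthogonal group, along vector fields built from the resolvent, and apply Stein's method. Stein's method with a smooth cutoff was used for semiparametric BvM theorems by Rosa [19], with applications to white noise and histogram models.

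Section 2 states the main theorem and Section 3 applies it. Section 4 compares it with earlier bounds. Section 5 contains the main proofs. Appendix A lists standard facts and Appendix B has the remaining proofs.

### 1.1 Notations

The spectral and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_2$. The variable $\zeta$ is standard normal. Divided differences are written $f[x,y]$ and $f[x,y,z]$. Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the fixed parameters $k,\eta,A$ introduced below, unless stated otherwise. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $Ce^{-cn}$.

## 2 Setup and main result

### 2.1 Setup

Write a covariance matrix as $\Sigma=U\Lambda U^\top$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_p>0$ and eigenvectors $u_1,\dots,u_p$. A star marks quantities evaluated at $\Sigma^*$. The sample covariance $S=n^{-1}\sum_iX_iX_i^\top$ has eigenvalues $\ell_1\ge\ell_2\ge\cdots$ and eigenvectors $\hat u_j$. We put $\ell_j=0$ for $j>p$.

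Fix $0\le k_0<k<\min(n,p)$ and let
$$J=\{k_0+1,\dots,k\},\qquad P_J=\sum_{a\in J}u_au_a^\top,\qquad \widehat P_J=\sum_{j\in J}\hat u_j\hat u_j^\top .$$
We call $\lambda_1,\dots,\lambda_k$ the spikes and the other eigenvalues the bulk. Define
$$\psi(x)=x+\frac1n\sum_{b>k}\frac{x\lambda_b}{x-\lambda_b},\qquad\text{so that}\qquad \psi'(x)=1-\frac1n\sum_{b>k}\frac{\lambda_b^2}{(x-\lambda_b)^2}.$$
We assume that, for some $\eta\in(0,1)$,
$$\lambda_1^*\le\frac1\eta,\quad \operatorname{Tr}\Sigma^*\le\frac n\eta,\quad \lambda^*_{k_0}-\lambda^*_{k_0+1}\ge\eta,\quad \lambda_k^*-\lambda_{k+1}^*\ge\eta,\quad \psi_*'(\lambda_k^*)\ge\eta. \tag{2.1}$$
The third condition is void if $k_0=0$. The last says that $\lambda^*_k$ lies above the phase transition [2, 3]. If the bulk eigenvalues all equal one and $p/n\to\gamma$, the threshold is $1+\sqrt\gamma$. Ties and near ties inside $J$ are allowed.

Let
$$\hat m(z)=\frac1{n-k}\sum_{j=k+1}^n\frac1{z-\ell_j}.$$
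We treat two problems together. Each has a target $\phi$, a centre $\hat\phi$, a variance $\sigma^2$ and a size parameter $\omega$.

**(E) Eigenvalues.**
$$\phi=\sum_{a\in J}\lambda_a,\qquad \hat\phi=\sum_{j\in J}\frac1{\hat m(\ell_j)},\qquad \sigma^2=\frac2n\sum_{a\in J}\frac{\lambda_a^2}{\psi'(\lambda_a)},\qquad\omega=\sqrt n .$$

**(P) Projectors.**
$$\phi=\|P_J-\widehat P_J\|_2^2,\qquad \hat\phi=2\sum_{j\in J}\Big(1+\frac{\hat m(\ell_j)}{\ell_j\hat m'(\ell_j)}\Big),\qquad \omega=\|\Sigma^*\|_2,$$
$$\sigma^2=\frac4n\sum_{a\in J}\frac{\lambda_a^4}{\psi(\lambda_a)^2}\Big(\frac{\psi''(\lambda_a)^2}{\psi'(\lambda_a)}-\frac{\psi'''(\lambda_a)}3\Big).$$

Note that $\psi'''(\lambda_a)<0$. In both cases $\|\Sigma^*\|_2\le C\omega\le C^2\sqrt n$, and $\sigma_*\asymp\omega/n$ once $\omega$ exceeds a constant.

### 2.2 Bayesian framework and main result

We consider priors $\Pi$ under which $U$ is Haar distributed and independent of $\Lambda$. The posterior $\Pi(\cdot\mid X)$ is formed with the Gaussian likelihood $p_\Sigma(X)$. Two properties of the prior enter.

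The first is *flatness in the spikes*. We call $\Pi$ $A$-flat if, on the set
$$\{\eta/2\le\lambda_k\le\lambda_1\le2/\eta,\ \lambda_k>\lambda_{k+1}\},$$
the law of $\Lambda$ agrees with a product of a finite measure $\Pi_1$ on the spikes and an arbitrary finite measure on the bulk, and $\Pi_1$ has the following form. It is a sum over the faces $F$ of the cone $\{\lambda_1\ge\dots\ge\lambda_k\}$, that is, over patterns of ties, of measures with Lebesgue densities $w_F\le1$ on $F$. Each $w_F$ either vanishes or has an $A$-Lipschitz logarithm. On the face without ties, $w_F\ge n^{-A}$.

The second is the *cost* of the prior. Let $\bar p_\Lambda=\int p_{U\Lambda U^\top}\,dU$ and $\bar p_\Pi=\int\bar p_\Lambda\,d\Pi$. We say that $\Pi$ has cost $K$ at $\Sigma^*$ if
$$K\ge\log n\qquad\text{and}\qquad\int\bar p_{\Lambda^*}^{\,2}/\bar p_\Pi\le e^K. \tag{2.2}$$

Let $\pi_0$ be a probability density on $(0,\infty)$. Under the *Dirichlet prior*, a distribution is drawn from the Dirichlet process with base measure $\pi_0(x)\,dx$, and $\Lambda$ is an ordered sample of size $p$ from it. Under the *independence prior*, $\Lambda$ is an ordered sample from $\pi_0$ itself. For inverse gamma $\pi_0$ the latter is the shrinkage inverse Wishart prior [5] with scalar scale matrix.

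**Proposition 2.1.** *Suppose that on $[\eta/2,2/\eta]$ the function $\log\pi_0$ is $A_0$-Lipschitz and $\pi_0\ge n^{-A_0}$. Then both priors are $A$-flat with $A=A(k,\eta,A_0)$.*

**Proposition 2.2.** *Let $L\ge\log(np)+|\log\lambda_p^*|$ be such that $\pi_0\ge e^{-L}$ on $[\lambda_p^*,2\lambda_1^*]$. Then the Dirichlet prior has cost $K\lesssim\sqrt n\,L^2$, and the independence prior has cost $K\lesssim pL$.*

Both are proved in Appendix B. We now state the main result.

**Theorem 2.3.** *Assume (2.1). Let $\Pi$ be $A$-flat with cost $K$ at $\Sigma^*$, and put*
$$\Diamond=\sqrt{\frac Kn}+\sqrt{\frac{\log n}{\omega}} .$$
*In both problems (E) and (P),*
$$\mathbb E_{\Sigma^*}\sup_{x\in\mathbb R}\Big|\Pi\Big(\frac{\phi-\hat\phi}{\sigma_*}\le x\,\Big|\,X\Big)-\mathbb P(\zeta\le x)\Big|\lesssim\Diamond, \tag{2.3}$$
$$\sup_{x\in\mathbb R}\Big|\mathbb P_{\Sigma^*}\Big(\frac{\phi^*-\hat\phi}{\sigma_*}\le x\Big)-\mathbb P(\zeta\le x)\Big|\lesssim\Diamond. \tag{2.4}$$
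*If $q_\beta$ is the posterior $\beta$-quantile of $\phi$, then*
$$\sup_{0<\beta<1}\big|\mathbb P_{\Sigma^*}(\phi^*\le q_\beta)-\beta\big|\lesssim\Diamond^{1/2}. \tag{2.5}$$

**Remark 2.1.** Posterior contraction is not assumed. The quantiles $q_\beta$ are computed without $\hat\phi$ or $\sigma_*$.

## 3 Examples

In this section $\Pi$ is the Dirichlet prior with $\pi_0(x)=(1+x)^{-2}$, so that $L\asymp\log(np)+|\log\lambda^*_p|$. Condition (2.1) fixes a unit of measurement, but the prior need not know it. The rescaled densities $t\pi_0(tx)$ with $n^{-C}\le t\le n^C$ satisfy Propositions 2.1 and 2.2 uniformly. Hence spikes that diverge at a common polynomial rate are also covered.

### 3.1 Eigenvalues of covariance matrix

**Corollary 3.1.** *Under (2.1), Theorem 2.3 holds in problem (E) with $\Diamond\asymp Ln^{-1/4}$. If $L=o(n^{1/4})$, the interval $[q_{\alpha/2},q_{1-\alpha/2}]$ contains $\sum_{a\in J}\lambda_a^*$ with probability tending to $1-\alpha$.*

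For a single spike, the variance is the classical $2\lambda^2/n$ of [8, 20] divided by $\psi'(\lambda)<1$. The next result shows that this inflation is unavoidable when the eigenvectors are unknown, even if the bulk eigenvalues are given.

**Proposition 3.2.** *Let $\Sigma^*=\Sigma_n^*$ satisfy (2.1). Let $\mathcal B_n$ consist of all $\Sigma$ with the same bulk eigenvalues as $\Sigma^*$ and with $\max_{a\le k}|\lambda_a-\lambda_a^*|\le n^{-1/4}$. In problem (E), for every $x>0$,*
$$\liminf_{n\to\infty}\ \inf_{\tilde\phi}\ \sup_{\Sigma\in\mathcal B_n}\mathbb P_\Sigma\big(|\tilde\phi-\phi|>x\sigma_*\big)\ge\mathbb P(|\zeta|>x),$$
*where the infimum is over all estimators.*

### 3.2 Spectral projectors of covariance matrix

**Corollary 3.3.** *Under (2.1), Theorem 2.3 holds in problem (P) with*
$$\Diamond\asymp Ln^{-1/4}+\big(\log n/\|\Sigma^*\|_2\big)^{1/2}.$$
*If this tends to zero, the credible ball $\{P:\|P-\widehat P_J\|_2^2\le q_{1-\alpha}\}$ contains $P_J^*$ with probability tending to $1-\alpha$.*

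If $p\asymp n$ and the eigenvalues are bounded below, then $\Diamond\asymp n^{-1/4}\log n$. The squared radius is then of order one, and exact coverage requires the posterior to find it to within $o(n^{-1/2})$.

## 4 Discussion and conclusions

The table lists sufficient conditions for the BvM theorem. It assumes Gaussian data, (2.1), fixed $k$ and eigenvalues bounded below.

| Prior | Eigenvalues | Projectors |
|---|---|---|
| Inverse Wishart [20, 21] | $p^2\ll n$ | $p^3\ll n$, or $p^2\ll n$ in spiked models |
| General priors of [20] | $p^5\ll n$ | $p^5\ll n$ |
| Independence (Theorem 2.3) | $p\ll n/\log n$ | $\log^2n\ll p\ll n/\log n$ |
| Dirichlet (Theorem 2.3) | $p\lesssim n$ | $\log^2n\ll p\lesssim n$ |

The method of [20] compares a posterior with the inverse Wishart posterior, which is valid for quadratic forms $v^\top\Sigma v$ in every dimension. The next statement explains why a different route is needed beyond $p\asymp\sqrt n$.

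**Proposition 4.1.** *There are absolute constants $c,C$ with the following property. For $C\le p\le n$ and any prior, invariant or not, there is a unit vector $v$ such that, with $\Sigma^*=I+vv^\top$,*
$$\mathbb E_{\Sigma^*}\,\Pi\big(\lambda_1-v^\top\Sigma v\ge c(\lambda_1-\lambda_2)p/n\ \big|\ X\big)\ge1/2 .$$

Here $\lambda_1^*=v^\top\Sigma^*v$. So for $p\gg\sqrt n$, no posterior that retains the spectral gap is uniformly $\sqrt n$-consistent for both the top eigenvalue and quadratic forms.

Theorem 2.3 has limitations. It uses Gaussian data, whereas the posterior approximations in [20] allow misspecification. It keeps $k$ and $\eta$ fixed. For projectors it does not cover $\|\Sigma^*\|_2\lesssim\log n$, which includes the regime where the limit is a Gaussian quadratic form. We do not claim that the rate $\Diamond$ is sharp, and we do not treat functionals of the whole bulk such as the log-determinant.

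## 5 Main proofs

### 5.1 Proof of Theorem 2.3

We may assume that $\Diamond$ is smaller than a constant of our choice. Put $\varepsilon=\sqrt{K/n}$, $s=\|\Sigma\|_2$ and $\psi_a=\psi(\lambda_a)$.

All matrices are written in the eigenbasis of $\Sigma$. Indices $a,a'$ are at most $k$, and indices $b,b'$ exceed $k$. Block subscripts $1$ and $2$ refer to this splitting. Let $X=(X_{(1)},X_{(2)})$ be the $n\times p$ data matrix in this basis, and set
$$G_0=X_{(2)}X_{(2)}^\top/n,\qquad Q(z)=X_{(1)}^\top(z-G_0)^{-1}X_{(1)}/n,$$
$$R(z)=(z-S)^{-1},\qquad W=R_{11},\qquad\Delta=S_{11}-\Lambda_1 .$$

**Step 0: Sampling estimates.** The three lemmas of this step are proved in Appendix B.

Call $\Lambda$ *$\tau$-regular* if $\lambda_1$, $\tau$ and $\operatorname{Tr}\Lambda/n$ are at most a constant $C_0$, while $\tau-\lambda_{k+1}$ and $\psi'(\tau)$ are at least $1/C_0$. On the half-plane $\operatorname{Re}w\ge\tau$ we then have
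$$|\psi[w,\tilde w]-1|\le1-\psi'(\tau),\qquad\operatorname{Re}(\psi(w)-w)\le\psi(\tau)-\tau. \tag{5.1}$$
For $\operatorname{Re}z\ge\psi(\tau)$, the map $w\mapsto z-\psi(w)+w$ is therefore a contraction of this half-plane. Its fixed point $\theta(z)$ solves $\psi(\theta)=z$, and is holomorphic and bi-Lipschitz in $z$. Put
$$m=\frac1\theta,\qquad r_i(z)=\frac{\theta}{z(\theta-\lambda_i)},\qquad r=\operatorname{diag}(r_a),\qquad\rho(w)=\frac{w\psi'(w)}{\psi(w)} .$$

**Lemma 5.1.** *Let $\Lambda$ be $\tau$-regular, let $\delta>0$ be small, and let $\mathcal D=\{\operatorname{Re}z\ge\psi(\tau)+\delta,\ |z|\le1/\delta\}$. For $\log n\le t\le cn$, the following hold with $\mathbb P_\Sigma$-probability at least $1-e^{-t}$. First, $\ell_{k+1}\le\|G_0\|\le\psi(\tau)+\delta/2$. Second, uniformly on $\mathcal D$,*
$$|\hat m-m|\lesssim\frac{1+s\sqrt{t/n}}n,\qquad\|Q-m\Lambda_1\|+\|\Delta\|\lesssim\sqrt{t/n}.$$
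*Third, $|\theta(\ell_a)-\lambda_a|\lesssim\sqrt{t/n}$ whenever $\ell_a\ge\psi(\tau)+2\delta$ or $\lambda_a\ge\theta(\psi(\tau)+2\delta)$. The constants depend on $k,C_0,\delta$.*

Fix $d\in(0,\eta/16]$ such that $\psi_*'\ge\eta/2$ on $[\lambda_k^*-8d,\infty)$. Let $\tau_j=\lambda_k^*-jd$ and $z_j=\psi_*(\tau_j)$. Then $\Lambda^*$ is $\tau_8$-regular. Let $\mathcal V$ be the set of $\Lambda$ with $\max_a|\lambda_a-\lambda_a^*|\le\delta_0$ whose bulk satisfies
$$\lambda_{k+1}\le\tau_4,\qquad\sum_b\lambda_b\le4n/\eta,\qquad|\psi-\psi_*|+|\psi'-\psi_*'|\le\delta_0\ \text{ on }[\tau_3,2/\eta]. \tag{5.2}$$
For small $\delta_0$, every $\Lambda\in\mathcal V$ is $\tau_3$-regular. Let $\mathcal E$ be the event that
$$\operatorname{Tr}S\le2n/\eta,\quad\ell_{k+1}\le z_7,\quad\max_a|\ell_a-\psi_*(\lambda_a^*)|\le\delta_1,\quad\sup_{[z_6,1/\delta_1]}|\hat m-m_*|\le\delta_1 .$$

**Lemma 5.2.** *For each small $\delta_0$ there is $\delta_1\le\delta_0$ such that $\mathbb P_{\Sigma^*}(\mathcal E^c)\le Ce^{-cn}$, and $\mathbb P_\Sigma(\mathcal E)\le Ce^{-cn}$ for all $\Lambda\notin\mathcal V$.*

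Let $\mathcal C$ be the boundary of the rectangle $[z_1,\psi_*(\lambda^*_{k_0+1}+d)]\times[-1,1]$, and write $\oint$ for $(2\pi i)^{-1}\oint_{\mathcal C}dz$. Fix $\delta_0$ so small that on $\mathcal E\cap\{\Lambda\in\mathcal V\}$ the contour has distance at least $c$ from all $\ell_j$ and $\psi_a$. It encloses exactly those with index in $J$. On $\mathcal C$, the matrix $R$ and all $r_i$ are then bounded.

A tilde denotes evaluation at a second point $\tilde z\in\mathcal C$. Define
$$c_{ab}=\frac{\lambda_a\lambda_b}{\lambda_a-\lambda_b}\asymp\lambda_b,\qquad C_a=\operatorname{diag}(c_{ab})_b,\qquad T_a=\frac1n\operatorname{Tr}(C_aR_{22}),$$
$$H_a=\frac1n\Big(\operatorname{Tr}(R_{22}C_a\tilde R_{22}C_a)-\tilde W_{aa}\operatorname{Tr}(R_{22}C_a^2)\Big),\qquad\bar\Phi_a=\lambda_a^2r_a\tilde r_a\frac{\psi[\lambda_a,\theta,\tilde\theta]}{\psi[\theta,\tilde\theta]} .$$
Note that $\psi_a=\lambda_a+\operatorname{Tr}C_a/n$. By the definition of divided differences,
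$$\frac{\psi[\lambda_a,\theta,\tilde\theta]}{\psi[\theta,\tilde\theta]}-\frac1{\tilde\theta-\lambda_a}=-\frac{z-\psi_a}{(\theta-\lambda_a)(\tilde\theta-\lambda_a)\psi[\theta,\tilde\theta]}. \tag{5.3}$$

**Lemma 5.3.** *Let $\Lambda\in\mathcal V$ and $\log n\le t\le cn$. With $\mathbb P_\Sigma$-probability at least $1-e^{-t}$, for all $a\le k$ and $z,\tilde z\in\mathcal C$,*
$$|T_a-1+(z-\psi_a)r_a|\lesssim\frac{1+s\sqrt{t/n}}n,\qquad|H_a+(z-\psi_a)\bar\Phi_a|\lesssim\frac{s^2}n\sqrt{t/n}.$$

**Step 1: Change of measure.** The supremum in (2.3) is unchanged when all observations are rotated by the same matrix. We may therefore draw $X$ from $\bar p_{\Lambda^*}$, and then $(U,\Lambda)$ from the posterior. Call this joint law $\mathbf P$. Its density with respect to the Bayesian joint law is $\bar p_{\Lambda^*}/\bar p_\Pi$. By (2.2) and Cauchy–Schwarz, every event $\mathcal A$ concerning $(U,\Lambda,X)$ satisfies
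$$\mathbf P(\mathcal A)^2\le e^K\sup_{U,\Lambda}\mathbb P_\Sigma(\mathcal A).$$
We write w.h.p. for "outside an event of $\mathbf P$-probability $O(n^{-10})$". Take $t=K+20\log n$. Then w.h.p. $\mathcal E$ holds, $\Lambda\in\mathcal V$, and the conclusions of Lemmas 5.1 and 5.3 hold *for the posterior draw*, with $\tau=\tau_3$ and $\sqrt{t/n}\asymp\varepsilon$.

The statements of Lemma 5.1 about the $\ell_j$ and $\hat m$ also hold for $\Lambda^*$. Comparing the two gives
$$|\theta-\theta_*|\lesssim\big(1+\varepsilon(s+s_*)\big)/n$$
on bounded subsets of $\{\operatorname{Re}z\ge z_2\}$. We have $(\psi-\psi_*)(\theta_*(z))=\psi(\theta_*(z))-\psi(\theta(z))$. By Cauchy's estimates, the same bound thus holds for $\psi-\psi_*$ and its first three derivatives near the $\lambda_a^*$.

Now $s^2\asymp1+n\psi''(\lambda_k^*)$, and $|\psi^{(j)}|\lesssim s^2/n$ for $2\le j\le4$ near the spikes. It follows that w.h.p.
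$$\max_a|\lambda_a-\lambda_a^*|\lesssim\varepsilon,\qquad s\asymp s_*,\qquad|\sigma^2/\sigma_*^2-1|\lesssim\varepsilon+1/\omega. \tag{5.4}$$

Let $\mathbf E$ denote integration under $\mathbf P$ over $\mathcal E\cap\{\Lambda\in\mathcal V\}$. The integrands below are $O(n^2)$ on this set, so events of probability $O(n^{-10})$ can be ignored.

**Step 2: The spike block.** We claim that w.h.p.
$$\|\Delta\|^2\lesssim\log n/n. \tag{5.5}$$
Condition on $X$ and on the bulk eigenvalues and eigenvectors. This fixes the span of $u_1,\dots,u_k$ and the compression of $S$ to it. By Step 1 we may assume that (5.2) holds and that the eigenvalues of this compression are within $\delta_0/2$ of the $\lambda_a^*$.

On $\mathcal V$, the conditional law has density proportional to
$$\exp\Big(-\frac n2\big(\operatorname{Tr}(\Lambda_1^{-1}S_{11})-\log\det(\Lambda_1^{-1}S_{11})-k\big)\Big)$$
with respect to the product of $\Pi_1$ and Haar measure on $O(k)$. The exponent is of exact order $-n\|\Delta\|^2$. By flatness, the reference measure has total mass $O(1)$ and gives mass at least $n^{-C}$ to $\{\|\Delta\|\le n^{-1/2}\}$. So $\mathcal V\cap\{\|\Delta\|^2>M\log n/n\}$ has conditional probability at most $Cn^{C-cM}$. Taking $M$ large proves (5.5).

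**Step 3: Rotations.** Let $\partial_{ab}$ be the derivative along the rotation that moves $u_a$ in the direction $u_b$, and $u_b$ in the direction $-u_a$. Put $\partial^a_v=\sum_bv_b\partial_{ab}$ for complex $v$. For $M=S$ or $M=R(z)$,
$$\begin{aligned}\partial_v^aM_{11}&=e_av^\top M_{21}+M_{12}ve_a^\top,\\ \partial_v^aM_{21}&=M_{22}ve_a^\top-ve_a^\top M_{11},\\ \partial_v^aM_{22}&=-ve_a^\top M_{12}-M_{21}e_av^\top .\end{aligned} \tag{5.6}$$
Also $\partial_{ab}\log p_\Sigma=nS_{ab}/c_{ab}$. For a smooth vector function $F=(F_b)$ of $U$, define
$$\mathsf d_a(F)=\sum_b\Big(S_{ab}F_b+\frac{c_{ab}}n\partial_{ab}F_b\Big).$$
By invariance of Haar measure, for every smooth $f$,
$$\mathbb E\big[\mathsf d_a(F)f\mid X,\Lambda\big]=-\frac1n\mathbb E\big[\partial^a_{C_aF}f\mid X,\Lambda\big]. \tag{5.7}$$

Let $\Xi_{aa'}=\mathsf d_a(R_{21}e_{a'})$, $\Psi=\operatorname{diag}(\psi_a)$ and $T=\operatorname{diag}(T_a)$. From (5.6) and $S_{12}R_{21}=(z-S_{11})W-I$ we get
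$$\Xi=(z-\Psi-\Delta)W-I+T .$$
In particular $\|\partial^a_v\Xi\|\lesssim\|v\|$. Taking $f=\overline{\Xi_{aa'}}$ in (5.7) gives $\mathbf E\|\Xi\|^2\lesssim1/n$.

By Lemma 5.3, w.h.p.
$$(z-\Psi)(W-r)=\Xi+\Delta W+O\big((1+\varepsilon s_*)/n\big). \tag{5.8}$$
Let $y^2=\int_{\mathcal C}\|W-r\|^2|dz|$. Then (5.5) and (5.8) give
$$\mathbf Ey^2\lesssim\log n/n. \tag{5.9}$$

A second application of (5.7) identifies the quadratic form that will determine the posterior variance.

**Lemma 5.4.** *Let $\Phi^a=R_{12}C_a\tilde R_{21}$. Uniformly in $z,\tilde z\in\mathcal C$,*
$$\mathbf E|\Phi^a_{aa}-\bar\Phi_a|\lesssim(s_*+\varepsilon s_*^2)/n .$$

*Proof.* Take $F=R_{22}C_a\tilde R_{21}e_a$. Using (5.6) and $S_{12}R_{22}=(z-S_{11})R_{12}$, we obtain
$$\mathsf d_a(F)=(z-\psi_a)\Phi^a_{aa}-(\Delta\Phi^a)_{aa}-\frac1n(R_{12}C_a^2\tilde R_{21})_{aa}+H_a. \tag{5.10}$$
Let $h(z)=\|\Lambda_2^{1/2}R_{21}\|_2\lesssim1$ and $\mathfrak h=\sup_z\mathbf Eh^2$. Then $\|C_aF\|\lesssim\tilde h$ and $|H_a|\lesssim s^2/n$.

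By (5.6), applying $\partial_v^a$ to the right side of (5.10) gives $O\big(\|v\|(h+\tilde h+s^2/n)\big)$. For the traces in $H_a$, this uses that $\partial^a_vR_{22}$ has rank at most two. Since $1\lesssim s_*\lesssim\sqrt n$, identity (5.7) with $f=\overline{\mathsf d_a(F)}$ yields
$$\mathbf E|\mathsf d_a(F)|^2\lesssim(\mathfrak h+s_*^2/n)/n .$$

For $\tilde z=\bar z$ we have $\Phi^a_{aa}\ge0$ and $\sum_a\Phi^a_{aa}\asymp h^2$. The two middle terms of (5.10) are $O(\varepsilon h\tilde h)$ w.h.p. and can be absorbed. Therefore
$$\mathfrak h\lesssim s_*^2/n+\sqrt{(\mathfrak h+s_*^2/n)/n},$$
which implies $\mathfrak h\lesssim s_*^2/n$. Hence $\mathbf E|\mathsf d_a(F)|\lesssim s_*/n$ for all $z,\tilde z$. Insert these bounds and Lemma 5.3 into (5.10). ∎

**Step 4: Linearization.** Put $\rho_a=\rho(\lambda_a)\asymp1$ and
$$g_a=\frac{\theta-\lambda_a}{\rho_a}\ \text{ in (E)},\qquad g_a=4-\frac{2\rho(\theta)}{\rho_a}\ \text{ in (P)},\qquad Z=\sum_{a\in J}\oint g_a\,(W_{aa}-r_a).$$
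We claim that w.h.p.
$$\hat\phi-\phi=Z+O\big(y^2+(1+\varepsilon s_*)/n\big). \tag{5.11}$$

Let $V=(u_a^\top\hat u_j)_{a,j\in J}$. For $F$ holomorphic and bounded near the rectangle,
$$M_F:=\oint FW_{JJ}=V\operatorname{diag}(F(\ell_j))V^\top .$$
Since $r_a\,dz=\rho(\theta)\,d\theta/(\theta-\lambda_a)$, we have $M_F=\operatorname{diag}(\rho_aF(\psi_a))+O(y)$. For small $y$ the matrix $V$ is thus invertible, and $\sum_{j\in J}F(\ell_j)=\operatorname{Tr}(M_FM_1^{-1})$. Expanding the inverse gives
$$\sum_{j\in J}F(\ell_j)-\sum_{a\in J}F(\psi_a)=\sum_{a\in J}\oint\frac{F(z)-F(\psi_a)}{\rho_a}(W_{aa}-r_a)+O(y^2). \tag{5.12}$$
This is trivially true when $y$ is not small.

By Lemma 5.1 and Cauchy's estimate, replacing $\hat m$ by $m$ changes $\hat\phi$ by $O((1+\varepsilon s_*)/n)$. In (E), apply (5.12) to $F=\theta$. In (P), use $-m/(zm')=\rho(\theta)$ and $\phi=2|J|-2\operatorname{Tr}M_1$, and apply (5.12) to $F=\rho\circ\theta$. This proves (5.11).

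We record a residue calculation. For a holomorphic function $F$ of $\theta$ and $a\in J$, set
$$\mathcal L_aF=\lambda_a\oint\frac{g_ar_aF(\theta)}{\theta-\lambda_a}=\lambda_a\,\frac{d}{d\theta}(g_a\rho F)\Big|_{\theta=\lambda_a}.$$
This equals $\lambda_aF(\lambda_a)$ in (E), and $2\lambda_a\rho_aF'(\lambda_a)$ in (P). At $\theta=\tilde\theta=\lambda_a$, the function $1/\psi[\theta,\tilde\theta]$ has value $1/\psi'$ and mixed derivative $\psi''^2/(2\psi'^3)-\psi'''/(6\psi'^2)$. So in both problems
$$\sigma^2=\frac2n\sum_{a\in J}(\mathcal L_a\otimes\mathcal L_a)\frac1{\psi[\theta,\tilde\theta]}. \tag{5.13}$$

**Step 5: Gaussian approximation.** Let $\beta_a=g_a/(z-\psi_a)$. Then $\oint\beta_ar_a=\kappa(\lambda_a)$, where $\kappa=1/\psi'$ in (E) and $\kappa=-\rho\psi''/\psi'^2$ in (P). Near the spikes, $\|\kappa\|_{C^1}\lesssim\omega^2/n$ w.h.p. Define
$$Z_0=\sum_{a\in J}\Big(\oint\beta_a\Xi_{aa}+\kappa(\lambda_a)\Delta_{aa}\Big).$$
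By (5.5), (5.8) and (5.9),
$$\mathbf E|Z-Z_0|\lesssim(\log n+\varepsilon s_*)/n. \tag{5.14}$$

Let $\chi(\Lambda)$ be the indicator of (5.2) times a smooth cutoff in the spikes. The cutoff equals one when $\max_a|\lambda_a-\lambda_a^*|\le\delta_0/2$ and vanishes when this maximum exceeds $\delta_0$. Write $\langle F\rangle=\int\chi F\,d\Pi(\cdot\mid X)$. Let $f\in C^1(\mathbb R)$ satisfy $|f|,|f'|\le4$. We integrate $\langle Z_0f(Z/\sigma_*)\rangle$ by parts.

For the terms with $\Xi$, use (5.7) and $\partial^a_{C_aR_{21}e_a}\tilde W_{a'a'}=2\delta_{aa'}\Phi^a_{aa}$.

For the terms with $\Delta$, note that $\partial_{\lambda_a}\log p_\Sigma=n\Delta_{aa}/(2\lambda_a^2)$. With $U$ and the bulk fixed, use the vector field $\sum_{a\in J}\lambda_a^2\kappa(\lambda_a)\partial_{\lambda_a}$. On $\mathcal V$ there are no ties between $J$ and its complement, so this field moves tied eigenvalues at equal speeds. It is therefore tangent to every face and to its boundary, and no boundary terms arise. By flatness, the terms coming from its divergence and from the derivatives of $w_F$ and $\chi$ are $O(\|\kappa\|_{C^1})$.

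Together these give, on $\mathcal E$,
$$\langle Z_0f(Z/\sigma_*)\rangle=\sigma_*^{-1}\langle\mathcal Kf'(Z/\sigma_*)\rangle+O\Big(\frac1n\int_{\mathcal V}\|\kappa\|_{C^1}\,d\Pi(\cdot\mid X)\Big),$$
where
$$\mathcal K=-\frac2n\sum_{a\in J}\Big(\oint\!\!\oint\beta_a\tilde g_a\Phi^a_{aa}+\lambda_a^2\kappa(\lambda_a)\,\partial_{\lambda_a}Z\Big).$$

The function $\theta$ does not depend on the spikes. Hence
$$\partial_{\lambda_a}Z=-\oint\frac{g_ar_a}{\theta-\lambda_a}+O(y).$$
Drop the term $O(y)$ and replace $\Phi^a_{aa}$ by $\bar\Phi_a$. Then $\mathcal K$ becomes
$$-\frac2n\sum_{a\in J}\lambda_a^2\oint\!\!\oint\beta_a\tilde g_ar_a\tilde r_a\Big(\frac{\psi[\lambda_a,\theta,\tilde\theta]}{\psi[\theta,\tilde\theta]}-\frac1{\tilde\theta-\lambda_a}\Big),$$
which is exactly $\sigma^2$ by (5.3) and (5.13). Recall that $\sigma_*\asymp\omega/n$ and $s_*\lesssim\omega$. Lemma 5.4, (5.4) and (5.9) now give
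$$\mathbf E|\mathcal K/\sigma_*^2-1|\lesssim\varepsilon+1/\omega .$$
Combining this with (5.14),
$$\mathbb E\Big[1_{\mathcal E}\sup_f\big|\big\langle f'(Z/\sigma_*)-(Z/\sigma_*)f(Z/\sigma_*)\big\rangle\big|\Big]\lesssim\varepsilon+\frac{\log n}\omega .$$

Since $\chi=1$ w.h.p., fact (A5) bounds the expected Kolmogorov distance between the posterior of $Z/\sigma_*$ and $\mathcal N(0,1)$ by the same quantity. By (5.9) and Markov's inequality, the remainder in (5.11) is $O(\sigma_*\Diamond)$ outside an event of $\mathbf P$-probability $O(\Diamond)$. This proves (2.3).

**Step 6: Sampling distribution and coverage.** Now take $\Sigma=\Sigma^*$ and work under $\mathbb P_{\Sigma^*}$. Then $X=Y\Lambda^{1/2}$ with $Y$ standard Gaussian, and (5.11) holds by the same proof. Let $\mu_i$ be the eigenvalues of $G_0$, and let $m_0=n^{-1}\sum_i(z-\mu_i)^{-1}$. All $L^1$ bounds in this step are taken on an event of overwhelming probability.

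By (B.3) and (B.5) below, $y^2$ and $m_0-m$ are $O(1/n)$ in $L^1$. Moreover
$$W_{aa}-r_a=zr_a^2(Q_{aa}-\lambda_am_0)+O_{L^1}(1/n).$$
Since $zr_a=\theta/(\theta-\lambda_a)$, diagonalizing $G_0$ gives
$$Z=\frac1n\sum_{a\in J}\sum_{i=1}^nh_{ai}(\zeta_{ai}^2-1)+O_{L^1}(1/n),\qquad h_{ai}=\mathcal L_a\frac{\theta}{\psi(\theta)-\mu_i}.$$
The $h_{ai}$ are real and bounded. The $\zeta_{ai}$ are independent standard normal variables, independent of $G_0$.

The conditional variance of the sum is
$$\frac2n\sum_{a\in J}(\mathcal L_a\otimes\mathcal L_a)\big(-\theta\tilde\theta\,m_0[z,\tilde z]\big).$$
Since $-\theta\tilde\theta\,m[z,\tilde z]=1/\psi[\theta,\tilde\theta]$, it equals $\sigma_*^2+O_{L^1}(n^{-2})$ by (5.13) and Cauchy's formula. The conditional Berry–Esseen error is $O(1/(n\sigma_*))=O(1/\omega)$. Markov's inequality handles the remainders, and (2.4) follows.

Finally, by (2.3) the posterior Kolmogorov distance is at most $\Diamond^{1/2}$ with probability $1-O(\Diamond^{1/2})$. On that event $(q_\beta-\hat\phi)/\sigma_*$ lies between the normal quantiles of orders $\beta\pm\Diamond^{1/2}$. Together with (2.4), this gives (2.5). ∎

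### 5.2 Proof of Proposition 3.2

For large $n$, every $\Sigma\in\mathcal B_n$ satisfies (2.1) with $\eta/2$, and $\sigma/\sigma_*\to1$ uniformly on $\mathcal B_n$. Let $\Pi$ fix the bulk at that of $\Sigma^*$ and make the spikes uniform on $\{\lambda_{k+1}^*<\lambda_k\le\dots\le\lambda_1\le4/\eta\}$. This prior is flat. It has cost $O(\log n)$ throughout $\mathcal B_n$, by the argument for the independence prior in Appendix B applied to $k$ coordinates.

Draw the true matrix from $\Pi'=\Pi(\cdot\mid\mathcal B_n)$. By convexity, its spikes are within $n^{-1/4}-n^{-3/8}$ of those of $\Sigma^*$ with probability at least $(1-n^{-1/8})^k$. By (5.4), $\Pi(\mathcal B_n\mid X)\to1$ in probability. So the posteriors under $\Pi$ and $\Pi'$ merge in total variation.

By (2.3), every interval of length $2x\sigma_*$ then has $\Pi'$-posterior probability at most $\mathbb P(|\zeta|\le x)+o_{\mathbb P}(1)$, uniformly in its position. This bounds the Bayes risk, and hence the maximal risk, from below. ∎

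### 5.3 Proof of Proposition 4.1

For every $\Sigma$,
$$\lambda_1-v^\top\Sigma v\ge(\lambda_1-\lambda_2)\sin^2\angle(u_1,v).$$
The Kullback–Leibler divergence between the samples generated by $v$ and $v'$ is $\frac n4\sin^2\angle(v,v')$. For small $\delta$, a volume argument gives $e^{cp}$ unit vectors whose pairwise sines lie in $[2\delta,C\delta]$.

Take $\delta^2$ to be a small multiple of $p/n$, and regard the posterior draw $u_1$ as a randomized estimator. By Fano's inequality, for one of these vectors $\sin\angle(u_1,v)\ge\delta$ with probability at least $1/2$. ∎

## Appendix A: Auxiliary results

**(A1) Gaussian concentration** [22]. Let $F$ be a bounded function of a standard Gaussian vector that is $b$-Lipschitz on a set of overwhelming probability. Then
$$|F-\mathbb EF|\lesssim b\sqrt t+\sup|F|\,e^{-cn}$$
with probability at least $1-e^{-t}$, for $1\le t\le cn$. To see this, apply the usual inequality to a bounded Lipschitz extension.

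**(A2) Hanson–Wright inequality** [22]. Let $Y$ be an $n\times q$ standard Gaussian matrix with $q$ fixed, and let $\|M\|\lesssim1$. For $1\le t\le n$, with probability at least $1-e^{-t}$,
$$\|Y^\top MY-(\operatorname{Tr}M)I\|\lesssim\sqrt{nt}.$$
Every fixed moment norm of the left side is $O(\sqrt n)$.

**(A3) Concentration on $SO(q)$** [16]. If $F$ is $b$-Lipschitz for the geodesic Hilbert–Schmidt metric, then $\mathbb Ee^{x(F-\mathbb EF)}\le e^{Cx^2b^2/q}$ for all real $x$.

**(A4) Inertia.** Let $x$ be real and not an eigenvalue of the symmetric matrix $M$. The number of eigenvalues of $M+BB^\top$ above $x$ equals that of $M$, plus the number of eigenvalues of $B^\top(x-M)^{-1}B$ above one. This follows by taking the two Schur complements of one block matrix.

**(A5) Stein's bound** [7]. The Kolmogorov distance between the law of $Z$ and $\mathcal N(0,1)$ is at most $\sup|\mathbb E(f'(Z)-Zf(Z))|$. The supremum is over $f\in C^1$ with $|f|,|f'|\le4$.

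## Appendix B: Auxiliary proofs

*Proof of Proposition 2.1.* By the Pólya urn formula [9, Chapter 4], under the Dirichlet prior the eigenvalues take the distinct values $x_1>\dots>x_N$, with multiplicities $p_1,\dots,p_N$, with probability element
$$\prod_{i=1}^N\frac{\pi_0(x_i)\,dx_i}{p_i}. \tag{B.1}$$
On $\{\lambda_k>\lambda_{k+1}\}$ this factorizes as required. For the independence prior only the face without ties occurs. In both cases the bounds on $w_F$ follow after moving a constant into the bulk factor. ∎

*Proof of Proposition 2.2.* By convexity, for any set $\mathcal A$ of spectra,
$$\int\bar p_{\Lambda^*}^{\,2}/\bar p_\Pi\le\Pi(\mathcal A)^{-1}\sup_{\Lambda\in\mathcal A}\int\bar p_{\Lambda^*}^{\,2}/\bar p_\Lambda .$$
We also use the joint convexity of $(f,g)\mapsto f^2/g$ and, for small symmetric $D,D'$, the Gaussian integral
$$\int p_{I+D}\,p_{I+D'}/p_I=\det(I-DD')^{-n/2}. \tag{B.2}$$

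Put $\nu=n^{-1/2}$. For the independence prior, let $\mathcal A$ require $\lambda_i/\lambda_i^*\in[1,1+\nu]$ for all $i$. Then $\Pi(\mathcal A)\ge e^{-CpL}$, and the supremum is at most $(1-\nu^2)^{-np/2}\le e^p$.

For the Dirichlet prior, split the true eigenvalues according to the intervals $[(1+\nu)^j,(1+\nu)^{j+1})$. There are $N\lesssim\sqrt nL$ nonempty groups. Let them have sizes $p_i$ and means $\bar\lambda_1>\dots>\bar\lambda_N$. Let $\mathcal A$ consist of the spectra with values $x_i=\bar\lambda_i(1+t_i)$ and multiplicities $p_i$, where
$$N-i<pNt_i/\nu<N-i+1 .$$
These values are decreasing, and (B.1) gives $\Pi(\mathcal A)\ge e^{-CNL}$.

Fix $\Lambda\in\mathcal A$. Average $p_{\Lambda^*}$ first over rotations within each group. Convexity and (B.2) give
$$\int\bar p_{\Lambda^*}^{\,2}/\bar p_\Lambda\le\prod_{i=1}^N\mathbb E\det(I-D_iOD_iO^\top)^{-n/2}.$$
Here $O$ is Haar distributed on $SO(p_i)$, and $D_i$ is diagonal with entries $\lambda^*/x_i-1$ for $\lambda^*$ in group $i$. Thus $\|D_i\|\le2\nu$ and $|\operatorname{Tr}D_i|\le\nu$. It suffices to bound each factor by an absolute constant, whatever the size $q=p_i$ of the group.

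Drop the index $i$ and let $F(O)=\log\det(I-DODO^\top)$. By the Cauchy–Binet formula, as in [15],
$$\mathbb Ee^F=\sum_{j=0}^q(-1)^j\mathsf e_j^2\Big/\binom qj,$$
where $\mathsf e_j$ is the $j$-th elementary symmetric function of the entries of $D$. The inequality $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$ and Cauchy's estimate give
$$|\mathsf e_j|\le x^{-j}\exp(x\nu+2qx^2\nu^2)\qquad(x>0).$$
Choosing $x=\nu^{-1}\sqrt{j/q}$ yields $\mathsf e_j^2\le e^2(e^4\nu^2)^j\binom qj$ for $j\ge1$. Hence $\mathbb Ee^F=1+O(\nu^2)$.

The Lipschitz constant of $F$ is $O(\|D\|\|D\|_2)=O(\nu^2\sqrt q)$. So (A3) with $x=1$ gives $\mathbb EF\ge-C\nu^2$. Applying (A3) again with $x=-n/2$,
$$\mathbb Ee^{-nF/2}\le\exp(Cn\nu^2+Cn^2\nu^4)\le C'.$$
Thus $K\lesssim NL\lesssim\sqrt nL^2$. ∎

In the remaining proofs $X=Y\Lambda^{1/2}$ with $Y$ standard Gaussian. The deterministic equivalents that appear are classical; see [13]. We need them with exponential tails and with constants free of $p$. Uniformity in $z,\tilde z$ always follows from a net of polynomial size, since $t\ge\log n$.

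*Proof of Lemma 5.1.* We first bound $\|G_0\|$ by Gordon's comparison argument [10]. Let $u$ range over the unit sphere, and $v$ over the ellipsoid $v^\top\Lambda_2^{-1}v\le1$. With independent standard Gaussian $\zeta,g,h$, compare the processes
$$u^\top Y_{(2)}v+\zeta\|v\|\qquad\text{and}\qquad\|v\|g^\top u+h^\top v .$$
Their variances agree and the first has larger covariances. By the inequalities of Slepian, Jensen and Cauchy–Schwarz,
$$\mathbb E\|X_{(2)}\|\le\mathbb E\sup_v(\|g\|\|v\|+h^\top v)\le\mathbb E\Big(\tau\|g\|^2+\sum_b\frac{\tau\lambda_bh_b^2}{\tau-\lambda_b}\Big)^{1/2}\le\sqrt{n\psi(\tau)} .$$
Put $x_j=\psi(\tau)+(j+1)\delta/8$. By Gaussian concentration, $\|G_0\|\le x_0$ w.o.p. Interlacing gives $\ell_{k+1}\le\|G_0\|$ and $\hat m-m_0=O(1/n)$, where $m_0=n^{-1}\operatorname{Tr}(z-G_0)^{-1}$.

From now on $z$ is bounded and $\operatorname{Re}z\ge x_1$. Expectations are restricted to events of overwhelming probability on which the resolvents involved are bounded. Changing such an event has an exponentially small effect. Let $\bar m=\mathbb E[m_0\mid\|G_0\|\le x_0]$.

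Extend $x\mapsto(z-x)^{-1}$ from $[0,x_0]$ to a function $f$ with $f$ and $f'$ bounded. The gradient of $n^{-1}\operatorname{Tr}f(G_0)$ in $Y$ is $2n^{-2}f'(G_0)Y_{(2)}\Lambda_2$. Its norm is $O(sn^{-3/2})$ on the convex set $\{\|Y\Lambda\|_2\le2s\sqrt n\}$, which has overwhelming probability. By (A1), with probability $1-e^{-t}$,
$$|m_0-\bar m|\lesssim(1+s\sqrt{t/n})/n.$$

For an index set $I\supset\{1,\dots,k\}$ with $|I|\le k+2$, let $G^I\preceq G_0$ be the matrix $XX^\top/n$ with the columns in $I$ removed. Put
$$\xi=Y_I^\top(z-G^I)^{-1}Y_I/n-\bar m\,\mathrm{Id}.$$
By interlacing, $n^{-1}\operatorname{Tr}(z-G^I)^{-1}=m_0+O(1/n)$. Since $s\lesssim\sqrt n$, the last bound and (A2) give, for each fixed $q$,
$$\|m_0-\bar m\|_{L^q}\lesssim1/n,\qquad\mathbb E\xi=O(1/n),\qquad\mathbb E\|\xi\|^q\lesssim n^{-q/2}. \tag{B.3}$$
They also give $\|\xi\|\lesssim\sqrt{t/n}$ with probability $1-e^{-t}$.

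It remains to show that $\bar m=m+O(1/n)$. The function $\bar m$ is the Cauchy transform of a probability measure on $[0,x_0]$. So $\bar\theta=1/\bar m$ has the Nevanlinna representation
$$\bar\theta(z)=z-a_0-\int\frac{d\varrho(x)}{z-x},$$
with $a_0$ real and $\varrho$ a positive measure on $[0,x_0]$. In particular
$$\operatorname{Re}\bar\theta(z)\ge\bar\theta(x)+\operatorname{Re}z-x\qquad(\operatorname{Re}z\ge x>x_0). \tag{B.4}$$

Take $I=\{1,\dots,k,b\}$. By (A4), $\lambda_b(\bar m+\xi_{bb})\le1$ at $z=x_1$ w.o.p. Hence $\lambda_b\le\bar\theta(x_1)+\delta/16$. By (B.4), $|1-\lambda_b\bar m|\ge c$ for $\operatorname{Re}z\ge x_2$. The Sherman–Morrison formula gives
$$zm_0-1=\frac1n\sum_b\frac{\lambda_b(\bar m+\xi_{bb})}{1-\lambda_b(\bar m+\xi_{bb})}.$$
Expand each term to second order and take expectations. By (B.3), the error in the $b$-th term is $O(\lambda_b/n)$. This includes the exceptional event, because the term is $O(\lambda_b\|Ye_b\|^2/n)$ when $\|G_0\|\le x_0$. We obtain
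$$\psi(\bar\theta(z))=z+O(1/n).$$

The function $\psi$ is convex on $(\lambda_{k+1},\infty)$, and it is larger at $\bar\theta(x_3)$ than at $\bar\theta(x_2)<\bar\theta(x_3)$. So it increases to the right of $\bar\theta(x_3)$. Since $\psi(\bar\theta(x_3))>\psi(\tau)$, we must have $\bar\theta(x_3)>\tau$. By (B.4), $\operatorname{Re}\bar\theta>\tau$ on $\mathcal D$. Now (5.1) yields $\bar\theta=\theta+O(1/n)$.

We may therefore replace $\bar m$ by $m$, in (B.3) and in the definition of $\xi$. This gives the bounds on $\hat m$ and $Q$. The bound on $\Delta$ is (A2).

Finally, by (A4), for real $x\in\mathcal D$ we have $\ell_a>x$ if and only if the $a$-th eigenvalue of $Q(x)$ exceeds one. That eigenvalue is $\lambda_a/\theta(x)+O(\sqrt{t/n})$. Since $\theta$ is increasing and bi-Lipschitz, the last claim follows. ∎

*Proof of Lemma 5.2.* For every $\Sigma$ we have w.o.p. that $\operatorname{Tr}S/\operatorname{Tr}\Sigma\in[1/2,2]$ and $\ell_1\ge\lambda_1/2$. The first claim follows from this and Lemma 5.1, with $t$ a small multiple of $n$.

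For the second claim, suppose that $\mathbb P_\Sigma(\mathcal E)>Ce^{-cn}$ with $C$ large and $c$ small. Then $\mathcal E$ meets each of the finitely many events of overwhelming probability used below. We show that $\Lambda\in\mathcal V$.

(i) By the first sentence of the proof, $\lambda_1\le C$ and $\operatorname{Tr}\Sigma\le4n/\eta$.

(ii) Let $I=\{1,\dots,k+1\}$. On $\mathcal E$, the matrix $G^I$ has at most $k$ eigenvalues above $z_7$. So one of $k+1$ equally spaced points $x\in[z_6,z_5]$ has distance at least $c$ from its spectrum. Apply (A2), conditionally on $G^I$, at each such point. With interlacing this gives
$$Y_I^\top(x-G^I)^{-1}Y_I/n\succeq(m_*(x)-3\delta_1)\,\mathrm{Id}.$$
Since $\ell_{k+1}<x$, fact (A4) forces $\lambda_{k+1}(m_*(x)-3\delta_1)\le1$. As $m_*(x)\ge1/\tau_5$, we get $\lambda_{k+1}\le\tau_4$ for small $\delta_1$.

(iii) By (i), $\Lambda$ is $\tau$-regular for a large constant $\tau$. Lemma 5.1 and $\mathcal E$ give $|m-m_*|\le2\delta_1$ on an interval $[M,M+1]$, with $M$ independent of $\delta_1$. Hence $|\psi-\psi_*|\lesssim\delta_1$ on $\theta_*([M,M+1])$. This interval has length at least one and lies in a bounded range.

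By (ii), $\psi-\psi_*$ is holomorphic and uniformly bounded on $\{\operatorname{Re}w>\tau_4+d/2\}$. By Montel's theorem and the identity theorem, it tends to zero on compact subsets as $\delta_1\to0$, uniformly over all such pairs $\Lambda,\Lambda^*$. So (5.2) holds for small $\delta_1$, with as small a constant as we wish in place of $\delta_0$.

(iv) Now $\Lambda$ is $\tau_3$-regular, and Lemma 5.1 gives $|\theta(\ell_a)-\lambda_a|\le\delta_1$. By (iii) and $\mathcal E$, the difference $|\ell_a-\psi(\lambda_a^*)|$ is as small as we wish. Hence $|\lambda_a-\lambda_a^*|\le\delta_0$. ∎

*Proof of Lemma 5.3.* By Lemma 5.1, w.o.p. $\|S\|\lesssim1$ and the spectrum of $S$ stays away from $\mathcal C$. There $R=f(S)$ for a bounded Lipschitz function $f$. Such functions are Lipschitz for the Frobenius norm. On $\{\|S\|\lesssim1\}$, the map $Y\mapsto S$ is $O(n^{-1/2})$-Lipschitz.

Since $\|C_a\|_2\lesssim s$, the function $T_a$ and both normalized traces in $H_a$ are $O(sn^{-3/2})$-Lipschitz there. By (A1), they deviate from their means by $O(s\sqrt{t/n}/n)$. It remains to compute the means.

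For $I$ as above, the Woodbury identity gives
$$zR_{II}=\big(\mathrm{Id}-\Lambda_I^{1/2}(m+\xi)\Lambda_I^{1/2}\big)^{-1}.$$
On $\mathcal C$ we have $|1-\lambda_im|\ge c$ for all $i$. So w.o.p., for $i,j\in I$,
$$R_{ij}=\delta_{ij}r_i+\sqrt{\lambda_i\lambda_j}\,\big(zr_ir_j\xi_{ij}+O(\|\xi\|^2)\big). \tag{B.5}$$
In particular $\tilde W_{aa}=\tilde r_a+O(\sqrt{t/n})$ with the required probability. By (B.3),
$$\mathbb ER_{bb}=r_b+O(1/n),\qquad\mathbb ER_{bb}\tilde R_{bb}=r_b\tilde r_b+O(1/n).$$
Partial fractions give $n^{-1}\sum_bc_{ab}r_b=1-(z-\psi_a)r_a$. This proves the bound for $T_a$.

For $b\ne b'$,
$$\mathbb E\,\xi_{bb'}\tilde\xi_{bb'}=\frac1{n^2}\mathbb E\operatorname{Tr}\big((z-G^I)^{-1}(\tilde z-G^I)^{-1}\big)=\frac1{n\theta\tilde\theta\,\psi[\theta,\tilde\theta]}+O(n^{-2}).$$
Hence, by (B.3) and (B.5),
$$\mathbb ER_{bb'}\tilde R_{bb'}=\frac{\lambda_b\lambda_{b'}}n\Big(\frac{z\tilde z\,r_b\tilde r_br_{b'}\tilde r_{b'}}{\theta\tilde\theta\,\psi[\theta,\tilde\theta]}+O(n^{-1/2})\Big)+O(e^{-cn}).$$
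Sum with weights $c_{ab}c_{ab'}/n$, using $\sum_bc_{ab}\lesssim n$ and $1\lesssim s^2\lesssim n$. Up to $O(s^2\sqrt{t/n}/n)$, the quantity $H_a$ equals
$$\frac1n\sum_bc_{ab}^2r_b(\tilde r_b-\tilde r_a)+\frac{z\tilde z}{\theta\tilde\theta\,\psi[\theta,\tilde\theta]}\Big(\frac1n\sum_bc_{ab}\lambda_br_b\tilde r_b\Big)^2 .$$
Both sums are multiples of
$$\psi[\lambda_a,\theta,\tilde\theta]=\frac1n\sum_b\frac{\lambda_b^2}{(\lambda_a-\lambda_b)(\theta-\lambda_b)(\tilde\theta-\lambda_b)},$$
and the expression simplifies to
$$\frac{\lambda_a^2\theta\tilde\theta}{z\tilde z}\,\psi[\lambda_a,\theta,\tilde\theta]\Big(\frac{\psi[\lambda_a,\theta,\tilde\theta]}{\psi[\theta,\tilde\theta]}-\frac1{\tilde\theta-\lambda_a}\Big).$$
By (5.3) this is $-(z-\psi_a)\bar\Phi_a$. ∎
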